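\documentclass[a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage{a4wide,amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cD}{\mathcal{D}}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\dv}{div}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\title{Positive Maps on $2\times 2$ Matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}

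\begin{document}
\maketitle

\begin{abstract}
\noindent
Positive linear maps $M_2\to M_n$ correspond to entanglement witnesses for a qubit and an $n$-level system. St{\o}rmer (1963) and Woronowicz (1976) described them for $n\le 3$, and their description fails for $n\geq4$. We give an explicit normal form for all of them, for every $n$. It adds to a decomposable map a difference of two Schur complements, taken with respect to an auxiliary Hermitian matrix $R$ and to its partial transpose. Positivity is certified by the numbers of positive and negative eigenvalues of these two matrices. The size of $R$ is $O(n^2)$. This order of growth is optimal, and our bound is exact for $n\le4$. By duality we obtain a necessary and sufficient separability criterion on $\C^2\otimes\C^n$, in closed form. The proof uses the determinantal curve of the map to build a positive definite Hermitian vector bundle on $\P^1\times\P^1$.
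\end{abstract}

\section{Introduction}

Positive maps between matrix algebras have been part of Operator Theory since the work of Stinespring \cite{Sti} and St{\o}rmer \cite{Sto}. The completely positive ones are given by a simple formula \cite{Sti,Choi}. Composing them with the transposition produces a second family, and sums of maps from the two families are called \emph{decomposable}. St{\o}rmer \cite{Sto} and Woronowicz \cite{Wor1} proved that all positive maps $M_2\to M_n$ are decomposable if $n\le3$, and Woronowicz showed that this is false for $n=4$. Twenty years later these results entered Quantum Information Theory. The partial transpose test of Peres \cite{Per} decides separability on $\C^2\otimes\C^n$ for $n\le3$ \cite{HHH}, but not for $n\ge4$ \cite{Hor}.

For $n\geq4$ there are families of examples \cite{Wor2,Tang,HK}, partial structure results \cite{MM}, numerical studies of the extreme rays \cite{HHMS}, and separability criteria for special classes of states \cite{KCKL}. Fawzi \cite{Faw} proved that no semidefinite program describes the cone of positive maps in these dimensions. General certificates of positivity come from sums of squares. The hierarchy of Doherty--Parrilo--Spedalieri \cite{DPS} reaches every strictly positive map. More recently, Dritschel--Klep--McCullough--Vol\v{c}i\v{c} \cite{DKMV} showed that every positive semidefinite matrix polynomial on the $2$-sphere is a sum of Hermitian squares, which covers all positive maps on $M_2$. Neither result bounds the size of the certificate in terms of $n$. To our knowledge, the problem left by \cite{Wor1} has remained open for every $n\geq4$:
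\begin{quote}
Find a formula that produces all positive maps from $M_2$ to $M_n$.
\end{quote}

We need some notation to state our answer. The \emph{Choi matrix} of $\Phi\colon M_2\to M_n$ is the $2\times2$ block matrix $W=(\Phi(E_{ij}))$. For any $2\times 2$ block matrix $Z=(Z_{ij})$ with blocks of equal, possibly rectangular, size, the \emph{partial transpose} is $Z^\Gamma=(Z_{ji})$. Thus $\Phi$ is decomposable when $W=P+Q^\Gamma$ with $P,Q\succeq0$. For a Hermitian matrix $R$, we write $n_+(R)$ and $n_-(R)$ for the numbers of positive and negative eigenvalues, and $R^+$ for the Moore--Penrose inverse.

\begin{definition}\label{def:adm}
A Hermitian matrix $R\in M_2\otimes M_{2k}$ is \textbf{admissible of order $k$} if
\[
n_-(R)=n_+(R^\Gamma)=k
\]
and there are no nonzero $z,w\in\C^2$, $\xi\in\C^{2k}$ with $z\otimes\xi\in\ker R$ and $w\otimes\xi\in\ker R^\Gamma$.
\end{definition}

The second condition is void when $R$ is invertible. For example, let $R_0$ be twice the flip of $\C^2\otimes\C^2$ minus the identity. It has eigenvalues $1,1,1,-3$, while $R_0^\Gamma$ has eigenvalues $3,-1,-1,-1$. So $R_0$ is admissible of order one. We put
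\[
k_n=\left\lfloor \frac{(n-2)(3n-4)}{8}\right\rfloor .
\]

\begin{theorem}\label{thm:main}
A linear map $M_2\to M_n$ is positive if and only if its Choi matrix can be written as
\begin{equation}\label{eq:nf}
W=P+Q^\Gamma+Y^*R^+Y-\Big((Y^\Gamma)^*(R^\Gamma)^+\,Y^\Gamma\Big)^\Gamma ,
\end{equation}
where $P,Q\succeq0$, the matrix $R$ is admissible of some order $k$, and $Y$ is a $4k\times 2n$ matrix with $\im Y\subset\im R$ and $\im Y^\Gamma\subset\im R^\Gamma$. One can always take $k\le k_n$.
\end{theorem}

We call \eqref{eq:nf} a \emph{normal form of order $k$}. Order zero means decomposable. Since $k_2=k_3=0$, the theorem contains the results of St{\o}rmer and Woronowicz, which its proof does not use. We prove it in the following geometric form, whose terms are explained in Definition \ref{def:pos}.

\begin{theorem}\label{thm:geo}
Let $A$ be a Hermitian $n\times n$ matrix of forms of bidegree $(1,1)$ on $\P^1\times\P^1$ that is positive semidefinite on the sphere of real points. Then $A$ is the Gram matrix of $n$ sections of a positive bundle of rank $n+1$ and charge at most $2k_n$.
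\end{theorem}

The passage between the two statements is made in Section \ref{sec:char}. Both are proved in Section \ref{sec:exist}, with one step postponed to Section \ref{sec:limits}. In Section \ref{sec:lower} we show that the quadratic growth of $k_n$ cannot be avoided.

\begin{theorem}\label{thm:lower}
Let $\kappa(n)$ be the least integer such that every positive map $M_2\to M_n$ has a normal form of order at most $\kappa(n)$. Then $\binom{\lfloor n/2\rfloor}{2}\le\kappa(n)\le k_n$, and $\kappa(4)=k_4=2$.
\end{theorem}

Section \ref{sec:sep} contains the dual statement, which extends the Peres--Horodecki criterion to every $n$.

\begin{theorem}\label{thm:sep}
Let $n\geq4$ and $k=k_n$, and let $\Pi$ exchange the two factors $\C^2$ of $\C^2\otimes\C^{2k}\otimes\C^2\otimes\C^n$. A state $\rho$ on $\C^2\otimes\C^n$ is separable if and only if $\rho^\Gamma\succeq0$ and
\begin{equation}\label{eq:sep}
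R^{-1}\otimes\rho\;\succeq\;\Pi\big((R^\Gamma)^{-1}\otimes\rho^\Gamma\big)\Pi
\end{equation}
for all Hermitian $R\in M_2\otimes M_{2k}$ such that $R$ has signature $(3k,k)$ and $R^\Gamma$ has signature $(k,3k)$.
\end{theorem}

In the first open case, $\C^2\otimes\C^4$, the test matrices $R$ are $8\times8$, with signatures $(6,2)$ and $(2,6)$.

Several classical ideas enter the proofs. Nonnegative real biquadratics in $(3,3)$ variables were studied through their determinantal curve and its real singular points by Quarez \cite{Qua}, Buckley--\v{S}ivic \cite{BS}, and Blekherman--Rai\c{t}\u{a}--Shankar--Sinn \cite{BRSS}. Solving a sum of squares problem first on a curve without real points goes back to Hilbert \cite{Hil}. Positive definite unimodular lattices containing a given matrix polynomial were used by Hanselka--Sinn \cite{HS} on the line, and in \cite{DKMV} on affine surfaces. The translation of bundles into linear algebra is the monad method of \cite{ADHM,BH}. What we add is a construction on the projective quadric with a bound on the charge, and the observation that the resulting monad is the formula \eqref{eq:nf}.

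The method relies on $\P^1\times\P^1$ being a surface, and we make no claim about maps on $M_m$ for $m\ge3$. The normal form is not unique, and we do not determine which normal forms span extreme rays.

\section{Positive maps and biquadratics}\label{sec:prel}

For a block matrix $Z$ and $x\in\C^2$, put $Z[x]=\sum\bar x_ix_jZ_{ij}$. If $W$ is the Choi matrix of $\Phi$, then $W[x]=\Phi(\bar xx^T)$. So $\Phi$ is positive exactly when $W$ is Hermitian and the biquadratic $y^*W[x]y$ is nonnegative. Such $W$ are called \textbf{block positive}.

Let $X=\P^1\times\P^1$, with homogeneous coordinates $(z,w)$ and the antiholomorphic involution $\sigma(z,w)=(\bar w,\bar z)$. The \textbf{real points} of $X$ are the fixed points $(x,\bar x)$. They form a sphere $S$, which is Zariski dense in $X$. For a matrix $M$ of bihomogeneous forms or rational functions, $M^*(z,w)$ denotes the conjugate transpose of $M(\bar w,\bar z)$. To a block matrix $Z$ we attach the matrix of forms of bidegree $(1,1)$
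\[
A_Z(z,w)=\sum_{i,j} w_iz_jZ_{ij}.
\]
It determines $Z$, it satisfies $A_Z^*=A_{Z^*}$, and $A_Z(x,\bar x)=Z[x]$.

For a coherent sheaf $\cF$ on $X$, let $\overline{\cF}$ be its conjugate under $\sigma$, so that $\overline{\cO(a,b)}=\cO(b,a)$. For a vector bundle $\cF$, put $\cF^\#=\overline{\cF}^\vee(1,1)$. In particular
\[
\cO^\#=\cO(1,1),\qquad \cO(1,0)^\#=\cO(1,0),\qquad \cO(0,1)^\#=\cO(0,1).
\]
A morphism $s\colon\cF\to\cG$ has an adjoint $s^*\colon\cG^\#\to\cF^\#$. Between sums of line bundles, this is the operation $M\mapsto M^*$. A \textbf{Hermitian form} on $\cF$ is a morphism $h\colon\cF\to\cF^\#$ with $h^*=h$, and it is \textbf{perfect} if it is an isomorphism. On the fibre over a real point it induces a Hermitian form in the usual sense, up to a positive factor.

\begin{definition}\label{def:pos}
A \textbf{positive bundle} is an algebraic vector bundle $\cU$ on $X$ with a perfect Hermitian form $h$ that is positive definite over $S$. Its \textbf{charge} is $-\chi(\cU(-1,-1))$. We say that $\cU$ \textbf{carries} $W$ if $A_W$ is the Gram matrix of $n$ sections of $\cU$, that is, $A_W=s^*hs$ for some $s\colon\cO^n\to\cU$.
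\end{definition}

A matrix carried by a positive bundle is clearly block positive. We will often use that $\chi(\cO(a,b))=(a+1)(b+1)$, and that $\cO(a,b)$ has no higher cohomology if $a,b\ge-1$. By a \textbf{circle} we mean a smooth $\sigma$-invariant curve $\Lambda\cong\P^1$ of bidegree $(1,1)$ that has real points. The degree of $\cO(1,1)$ on $\Lambda$ is two.

\begin{lemma}\label{lem:vanish}
Let $\cU$ be a positive bundle of rank $r$.
\begin{enumerate}
\item $H^0(\cU(a,b))=0$ if $a+b\le-2$, and $H^2(\cU(a,b))=0$ if $a+b\ge-4$.
\item $\cU|_\Lambda\cong\cO_{\P^1}(1)^r$ for every circle $\Lambda$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $s\colon\cO(-a,-b)\to\cU$ is nonzero, then $s^*hs$ is a form of bidegree $(a+b+1,a+b+1)$ that is positive somewhere on $S$. Hence $a+b\ge-1$. The claim on $H^2$ follows by Serre duality, as $\cU^\vee\cong\overline{\cU}(-1,-1)$.

In the same way, a nonzero morphism $\cO_{\P^1}(m)\to\cU|_\Lambda$ gives a nonzero section of $\cO_{\P^1}(2-2m)$. So all summands of $\cU|_\Lambda$ have degree at most one. Since $h$ is perfect, $\cU|_\Lambda$ has degree $r$.
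\end{proof}

The resolution of the diagonal of $X$ gives the following standard tool.

\begin{theorem}[\cite{Bei,Buc}]\label{thm:bei}
For every coherent sheaf $\cF$ on $X$ there is a spectral sequence, converging to $\cF$ in total degree $0$ and to zero in the other degrees, whose first page has the rows
\[
H^j(\cF(-1,-1))\otimes\cO(-1,-1)\longrightarrow
\begin{matrix}H^j(\cF(-1,0))\otimes\cO(-1,0)\\ \oplus\\ H^j(\cF(0,-1))\otimes\cO(0,-1)\end{matrix}
\longrightarrow H^j(\cF)\otimes\cO
\]
in the columns $-2,-1,0$.
\end{theorem}

\section{Characterization of the normal form}\label{sec:char}

We now show that normal forms and positive bundles are two descriptions of the same thing. The link is a dilation of $W$ to a space with an indefinite inner product.

\begin{definition}\label{def:dil}
A \textbf{dilation of charge $c$} of $W$ consists of a bundle $E=\cO(1,0)^p\oplus\cO(0,1)^q$, invertible Hermitian matrices $J_1\in M_p$ and $J_2\in M_q$, and morphisms $\alpha\colon\cO^c\to E$ and $\gamma\colon\cO^n\to E$. We require that $\alpha$ is injective on every fibre, and that $J=J_1\oplus J_2$ satisfies
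\begin{equation}\label{eq:dil}
n_-(J)=c,\qquad \alpha^*J\alpha=0,\qquad \alpha^*J\gamma=0,\qquad \gamma^*J\gamma=A_W .
\end{equation}
\end{definition}

We write $\alpha=(u,v)$ if $\alpha(z,w)\xi=\big(u(z\otimes\xi),v(w\otimes\xi)\big)$ with constant matrices $u,v$, and likewise $\gamma=(f,g)$. Expanding the product gives
\begin{equation}\label{eq:pair}
(u,v)^*J(f,g)=A_Z\qquad\text{with}\qquad Z=u^*J_1f+(v^*J_2g)^\Gamma .
\end{equation}

\begin{theorem}\label{thm:char}
For a Hermitian $W\in M_2\otimes M_n$ and an integer $c$, the following are equivalent:
\begin{enumerate}
\item $c$ is even and nonnegative, and $W$ has a normal form of order $c/2$;
\item $W$ has a dilation of charge $c$;
\item $W$ is carried by a positive bundle of charge $c$.
\end{enumerate}
In the passage between 2 and 3, the rank of the bundle is $p+q-2c$.
\end{theorem}

\begin{proof}
\emph{1 implies 2.} Take $J_1=R^+\oplus I$ on $\im R\oplus\C^{2n}$ and $J_2=-(R^\Gamma)^+\oplus I$ on $\im R^\Gamma\oplus\C^{2n}$. Put
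\[
u=\begin{pmatrix}R\\0\end{pmatrix},\qquad v=\begin{pmatrix}R^\Gamma\\0\end{pmatrix},\qquad
f=\begin{pmatrix}Y\\P^{1/2}\end{pmatrix},\qquad g=\begin{pmatrix}Y^\Gamma\\Q^{1/2}\end{pmatrix}.
\]
By \eqref{eq:pair}, the three products in \eqref{eq:dil} correspond to $R-R$, to $Y-Y$, and to the right hand side of \eqref{eq:nf}. The two conditions of Definition \ref{def:adm} give $n_-(J)=c$ and the injectivity of $\alpha$.

\emph{2 implies 3.} The sheaf $\cU=\ker(\alpha^*J)/\im\alpha$ is a vector bundle of rank $p+q-2c$, and $J$ induces a perfect Hermitian form on it. Over a real point, $\im\alpha$ is an isotropic subspace of dimension $c=n_-(J)$. Hence the induced form there is positive definite. The morphism $\gamma$ gives $n$ sections of $\cU$ with Gram matrix $A_W$. After twisting by $\cO(-1,-1)$, only the last term of the complex $\cO^c\to E\to\cO(1,1)^c$ has nonzero Euler characteristic. So the charge is $c$.

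\emph{3 implies 2.} Apply Theorem \ref{thm:bei} to $\cU(-1,-1)$. By Lemma \ref{lem:vanish}, only the row $j=1$ is nonzero. Therefore $\cU$ is the cohomology of a complex
\begin{equation}\label{eq:monad}
\mathbf M\colon\qquad \cO^{c'}\xrightarrow{\ \alpha\ }E=\cO(1,0)^p\oplus\cO(0,1)^q\xrightarrow{\ \beta\ }\cO(1,1)^{c}
\end{equation}
with $\alpha$ injective and $\beta$ surjective. As $\cU$ is locally free, $\alpha$ is injective on fibres. The adjoint complex $\mathbf M^\#$ has the same shape, and its cohomology is $\cU^\#$.

There are no higher Ext groups between the four line bundles in \eqref{eq:monad}. So a morphism between the cohomology bundles of two such complexes lifts to a chain map, uniquely up to homotopy. All homotopies vanish, because $\Hom(E,\cO)=\Hom(\cO(1,1),E)=0$. Thus $h$ lifts to a unique isomorphism $\mathbf M\to\mathbf M^\#$, and in particular $c'=c$. By uniqueness, its middle component $J\colon E\to E^\#=E$ satisfies $J^*=J$. There are no nonzero morphisms between $\cO(1,0)$ and $\cO(0,1)$, so $J=J_1\oplus J_2$ with constant matrices.

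The chain map identifies $\beta$ with $\alpha^*J$, and $h$ is the form induced by $J$. Since $h$ is positive definite over $S$, we have $n_-(J)=c$. Finally $H^1(\cO)=0$, so the given sections of $\cU$ lift to a morphism $\gamma\colon\cO^n\to\ker\beta$.

\emph{2 implies 1.} We first check that $n_-(J_1)=n_-(J_2)$. Assume that $J_1,J_2$ are diagonal, and keep the $c$ rows of $\alpha(x,\bar x)$ on which $J$ is negative. They form an invertible matrix for every $x\neq0$, since a nonzero isotropic vector has a nonzero negative component. Its determinant is a continuous map $\C^2\setminus\{0\}\to\C\setminus\{0\}$. Along the loop $\theta\mapsto e^{i\theta}x$ it has winding number $n_-(J_1)-n_-(J_2)$. This loop is contractible, so $n_-(J_1)=n_-(J_2)=c/2$.

Next, let $e\in\C^p$ be a nonzero vector that is $J_1$-orthogonal to $\im u$. It defines a nonzero morphism $\cO(1,0)\to\ker(\alpha^*J)$. The induced morphism to the positive bundle $\cU$ is nonzero, because $\Hom(\cO(1,0),\cO)=0$. Hence $e^*J_1e>0$. We conclude that $\C^p$ is the $J_1$-orthogonal direct sum of $\im u$ and a positive definite subspace. The same holds for $\C^q$ and $\im v$.

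Put $R=u^*J_1u$ and $Y=u^*J_1f$. By \eqref{eq:dil} and \eqref{eq:pair},
\[
R^\Gamma=-v^*J_2v,\qquad Y^\Gamma=-v^*J_2g .
\]
The two orthogonal decompositions show that $\ker R=\ker u$, $\ker R^\Gamma=\ker v$, $n_-(R)=n_-(J_1)$ and $n_+(R^\Gamma)=n_-(J_2)$. So $R$ is admissible of order $c/2$.

Write $f=uB+f'$ with $\im f'$ orthogonal to $\im u$. Then $Y=RB$, and
\[
f^*J_1f=B^*RB+P=Y^*R^+Y+P,\qquad P=f'^*J_1f'\succeq0 .
\]
In the same way $\im Y^\Gamma\subset\im R^\Gamma$, and $g^*J_2g=-(Y^\Gamma)^*(R^\Gamma)^+Y^\Gamma+Q$ with $Q\succeq0$. Since $W=f^*J_1f+(g^*J_2g)^\Gamma$, we obtain \eqref{eq:nf}.
\end{proof}

\section{Positive maps which have a normal form}\label{sec:exist}

By Theorem \ref{thm:char}, it remains to construct a positive bundle of small charge that carries a given block positive $W$. We do this first when the curve $\det A_W=0$ is smooth and has no real points. The general case will follow by passing to the limit.

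\begin{theorem}[Witt \cite{Wit}]\label{thm:witt}
Let $C$ be a smooth, projective, geometrically irreducible real curve without real points. Then every element of the function field $\R(C)$ is a sum of two squares. Equivalently, it equals $\varphi\varphi^*$ for some $\varphi\in\C(C)$.
\end{theorem}

\begin{lemma}\label{lem:iso}
Let $C\subset X$ be a smooth irreducible $\sigma$-invariant curve of genus $g$ that does not meet $S$. Let $\cL_1,\cL_2$ be line bundles on $C$ with perfect Hermitian pairings $b_i\colon\cL_i\otimes\overline{\cL_i}\to\cO_C(m,m)$. Then $\cL_1\oplus\cL_2$ has a line subbundle $\cN$ that is isotropic for $b_1\oplus b_2$ and satisfies
\[
\deg\cN\ge\deg\cL_1-g-1 .
\]
\end{lemma}

\begin{proof}
Choose nonzero rational sections $\lambda_i$ of $\cL_i$. The quotient $-b_1(\lambda_1,\lambda_1)/b_2(\lambda_2,\lambda_2)$ lies in $\R(C)$. By Theorem \ref{thm:witt}, we may rescale $\lambda_2$ so that $(\lambda_1,\lambda_2)$ is isotropic. The divisor $\Delta=\dv\lambda_1-\dv\lambda_2$ then satisfies $\Delta+\sigma\Delta=0$. As $\sigma$ has no fixed points on $C$, we can write $\Delta=\sigma D-D$.

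Adding a multiple of $p+\sigma p$ to $D$, for any $p\in C$, does not change $\Delta$. So we may assume that $\deg D\in\{g,g+1\}$. By Riemann--Roch, $D+\dv\varphi$ is effective for some rational function $\varphi$. Replace $(\lambda_1,\lambda_2)$ by $(\varphi^*\lambda_1,\varphi\lambda_2)$. This section is still isotropic, and $D$ is replaced by $D+\dv\varphi$. We may therefore assume that $D\ge0$.

Now the divisor $\dv\lambda_1-\sigma D=\dv\lambda_2-D$ is bounded above by both $\dv\lambda_1$ and $\dv\lambda_2$. Hence the line subbundle generated by $(\lambda_1,\lambda_2)$ has degree at least $\deg\cL_1-\deg D$.
\end{proof}

\begin{theorem}\label{thm:smooth}
Suppose that $A=A_W$ is positive definite on $S$, and that $d=\det A$ defines a smooth curve $C$. Then $W$ is carried by a positive bundle of rank $n+1$ and charge at most $2k_n$.
\end{theorem}

\begin{proof}
The curve $C$ has bidegree $(n,n)$. It is therefore irreducible, of genus $g=(n-1)^2$, and $\cO_C(1,1)$ has degree $2n$. Since $C$ is smooth, $A$ has corank one at each of its points. So the cokernel $\cL$ of $A\colon\cO^n\to\cO(1,1)^n$ is a line bundle on $C$. From $\chi(\cL(-1,-1))=n$ we get $\deg\cL=n^2+n$.

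Let $a=\lfloor(n+1)/2\rfloor$ and $b=n+1-a$. On the bundle $\cD=\cO(1,1)^n\oplus\cO(a,b)$ consider the rational Hermitian form
\[
h=A^{-1}\oplus d^{-1}=\frac1d\,\big(\adj A\oplus1\big).
\]
It is regular and perfect away from $C$, and positive definite over $S$. We will remove its pole by passing to a subsheaf.

On $C$, the matrix $\adj A$ has rank one everywhere, and $(\adj A)A=A(\adj A)=0$. Hence the numerator of $h$ descends to the quotient $\cL\oplus\cO_C(a,b)$ of $\cD$. There it is an orthogonal sum of two perfect pairings with values in $\cO_C(n+1,n+1)$. Lemma \ref{lem:iso} gives an isotropic line subbundle $\cN$ with $\deg\cN\ge n^2+n-g-1$. Let $\cU\subset\cD$ be the preimage of $\cN$.

The quotient $\cD/\cU$ is a line bundle on $C$. So $\cU$ is locally free of rank $n+1$, and the inclusion $\cU\to\cD$ has determinant $d$. Since $\cN$ is isotropic, the numerator of $h$ is divisible by $d$ on $\cU$. Thus $h$ is regular on $\cU$. The determinant of $h$ on $\cD$ is $d^{-2}$, and restricting to $\cU$ multiplies it by $dd^*=d^2$. So $h$ is perfect on $\cU$, and $\cU$ is a positive bundle. The morphism $s=(A,0)\colon\cO^n\to\cD$ takes values in $\cU$, and $s^*hs=AA^{-1}A=A$.

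To compute the charge, we use the exact sequence
\[
0\to\cO^n\oplus\cO(a-n,b-n)\to\cU\to\cN\to0 .
\]
Since $(a-n)(b-n)=ab-n$, it gives
\[
\chi(\cU(-1,-1))=(ab-n)+(\deg\cN-2n+1-g)\ge ab-g-1 .
\]
As $ab\ge n(n+2)/4$, the charge is at most
\[
(n-1)^2+1-\frac{n(n+2)}4=\frac{(n-2)(3n-4)}{4}.
\]
The charge is even by Theorem \ref{thm:char}, so it is at most $2k_n$.
\end{proof}

We can now prove the main result, using Theorem \ref{thm:closed} from the next section.

\begin{proof}[Proof of Theorems \ref{thm:main} and \ref{thm:geo}]
The bundle $M_n\otimes\cO(1,1)$ is globally generated. By Bertini's theorem, its general section $A_Z$ is transversal to the strata of matrices of given rank. Corank at least two occurs in codimension four, so $\det A_Z$ defines a smooth curve. The Hermitian matrices are a real form of $M_2\otimes M_n$, so this holds on a dense set of Hermitian $Z$.

Let $W$ be block positive. Then $A_{W+\varepsilon I}$ is positive definite on $S$ for $\varepsilon>0$, and this is an open condition. Hence $W$ is a limit of matrices to which Theorem \ref{thm:smooth} applies. By Theorem \ref{thm:closed}, $W$ is carried by a positive bundle of rank $n+1$ and charge at most $2k_n$. This proves Theorem \ref{thm:geo}, and Theorem \ref{thm:char} gives a normal form of order at most $k_n$. Conversely, a matrix in normal form is carried by a positive bundle, so it is block positive.
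\end{proof}

\section{Limits of positive bundles}\label{sec:limits}

The matrices in a dilation need not stay bounded as $W$ varies in a compact set. We therefore take limits of the bundles, by extending a lattice as in Langton's work \cite{Lan}. Positivity tells us which lattice to use.

\begin{theorem}\label{thm:closed}
Fix $r$ and $c$. The set of $W\in M_2\otimes M_n$ that are carried by a positive bundle of rank $r$ and charge at most $c$ is closed.
\end{theorem}

\begin{proof}
In a dilation we may take $J_1,J_2$ diagonal with entries $\pm1$. By Theorem \ref{thm:char}, our set is then a finite union of projections of semialgebraic sets of dilations. Let $W_0$ be in its closure. We apply curve selection, semialgebraic choice and Puiseux expansion \cite{BCR}, and replace the parameter by a power of itself. This gives a fixed $J$ and matrices $u,v,f,g$ over the field $K$ of convergent Laurent series in $t$, with the following property. For small $t>0$ they form a dilation of charge $c'\le c$ of a matrix $W(t)$, with $p+q-2c'=r$, and $W(t)\to W_0$ as $t\to0$.

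Let $\mathcal X=X\times\operatorname{Spec}\C\{t\}$, with the involution extended by $t^*=t$. This is a regular scheme of dimension three with special fibre $X_0\cong X$. Injectivity of $\alpha$ on all fibres is a Zariski open condition on $(u,v)$, so it also holds over $K$. We obtain a bundle $\cU_K$ on the generic fibre with a perfect Hermitian form $h$. It has sections $s_1,\dots,s_n$ with Gram matrix $A_{W(t)}$, and $\chi(\cU_K(-1,-1))=-c'$.

We first choose the lattice. Let $V$ be the space of rational sections of $\cU_K$. Dividing by $z_1w_1$, we regard $h$ as a Hermitian form on $V$ with values in the function field of $\mathcal X$. Let $\mathfrak o$ be the local ring of $\mathcal X$ at the generic point of $X_0$. It is a discrete valuation ring with uniformizer $t$ and residue field $\C(X)$. Pick an orthogonal basis $e_1,\dots,e_r$ of $V$. After substituting $t^2$ for $t$ and multiplying each $e_i$ by a power of $t$, all $h(e_i,e_i)$ are units of $\mathfrak o$. Put $L=\sum\mathfrak o\,e_i$.

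The residue $\epsilon_i\in\C(X)$ of $h(e_i,e_i)$ is nonzero. It is nonnegative on $S$ wherever it is defined, since this is true of $h(e_i,e_i)$ for small $t>0$. As $S$ is Zariski dense, an equation $\sum\epsilon_i\varphi_i\varphi_i^*=0$ in $\C(X)$ forces all $\varphi_i=0$. Thus $h(e,e)$ is a unit for every $e\in L\setminus tL$. It follows that
\[
L=\{e\in V\colon h(e,e)\in\mathfrak o\}.
\]
In particular $s_1,\dots,s_n\in L$, because $W(t)$ is holomorphic at $t=0$.

Let $\cF$ be the sheaf on $\mathcal X$ of those sections of $\cU_K$ that lie in $L$. If $\cF'$ is any coherent reflexive extension of $\cU_K$, then $t^m\cF'\subset\cF\subset t^{-m}\cF'$ for large $m$. So $\cF$ is coherent, and it is flat over $\C\{t\}$. Its restriction $\cF_0=\cF/t\cF$ embeds into the constant sheaf $L/tL$, so it is torsion free. Therefore $\cF_0$ is locally free outside a finite subset of $X_0$, which we may take $\sigma$-invariant. By flatness, $\cF$ is locally free outside the same finite set.

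The form $h$ is regular and perfect at all points of codimension one of $\mathcal X$. Hence it is regular and perfect outside that finite set. Its restriction to $X_0$ therefore extends to a perfect Hermitian form on the vector bundle $\cU=\cF_0^{\vee\vee}$. Generically this form is diagonal with entries $\epsilon_i$. It is thus positive definite on a dense subset of $S$ and, being perfect, on all of $S$.

The $s_i$ restrict to sections of $\cU$ with Gram matrix $A_{W_0}$. Finally, $\cU/\cF_0$ has finite length, so flatness gives
\[
\chi(\cU(-1,-1))\ge\chi(\cF_0(-1,-1))=-c' . \qedhere
\]
\end{proof}

\section{Maps of large order}\label{sec:lower}

In this section we prove Theorem \ref{thm:lower}. The real singular points of the determinantal curve force a large charge.

\begin{prop}\label{prop:zeros}
Suppose that $W$ is carried by a positive bundle of charge $c$. If $d=\det A_W$ is an irreducible polynomial with $N$ zeros on $S$, then
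\[
c\ge N-\left\lfloor (n+1)^2/4\right\rfloor .
\]
\end{prop}

\begin{proof}
Write $A_W=s^*hs$, and consider the exact sequence
\[
0\to\cG\to\cU\xrightarrow{\ s^*h\ }\cO(1,1)^n\to\mathcal T\to0 .
\]
The sheaf $\mathcal T$ is supported in the curve $C=\{d=0\}$. If its support were all of $C$, then the maximal minors of both $s^*$ and $s$ would vanish on $C=\sigma C$. By the Cauchy--Binet formula $d$ would vanish doubly on $C$, which is false. So $\mathcal T$ has finite length. At a real zero of $d$ the map $s$ is not injective, since $h$ is definite there. Hence the length is at least $N$. Also $H^0(\cG(-1,-1))=0$ by Lemma \ref{lem:vanish}. Taking Euler characteristics, we find
\begin{equation}\label{eq:low}
c\ge N-n-h^2(\cG(-1,-1)).
\end{equation}

Choose a circle $\Lambda$ that avoids the support of $\mathcal T$. Then $\cG|_\Lambda$ is the kernel of a surjection $\cO_{\P^1}(1)^r\to\cO_{\P^1}(2)^n$, by Lemma \ref{lem:vanish}. So $\cG|_\Lambda=\bigoplus\cO_{\P^1}(1-e_i)$ with $e_i\ge0$ and $\sum e_i=n$. The restriction sequences give
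\[
h^2(\cG(j-1,j-1))\le h^2(\cG(j,j))+h^1(\cG(j,j)|_\Lambda),
\]
and $h^2(\cG(j,j))=0$ for large $j$. Therefore
\[
h^2(\cG(-1,-1))\le\sum_{j\ge0}\sum_i\max(0,e_i-2j-2)\le\sum_{j\ge0}\max(0,n-2j-2)=\left\lfloor\frac{(n-1)^2}4\right\rfloor .
\]
Inserting this in \eqref{eq:low} proves the claim.
\end{proof}

To produce examples, we start from a decomposable map whose determinantal curve has two conjugate components. We then smooth one node and keep all the others.

\begin{lemma}\label{lem:example}
Let $F$ be a form of bidegree $(a,b)$ that defines a smooth curve, with $a,b\ge1$ and $a+b=n$. Suppose that $F$ has exactly $m=a^2+b^2$ zeros $p_1,\dots,p_m$ on $S$, and that $F^*$ is not a multiple of $F$. Then there is a block positive $W\in M_2\otimes M_n$ such that $\det A_W$ is irreducible and has exactly $m-1$ zeros on $S$.
\end{lemma}

\begin{proof}
The curves $F=0$ and $F^*=0$ are irreducible and distinct, and their intersection number is $m$. So they meet exactly at the $p_i$, and transversally.

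Choose a line bundle $\cM$ on $\{F=0\}$ such that $\cM(-1,-1)$ has no cohomology. Any line bundle whose twist is general of degree one less than the genus will do. Then $\cM(-1,0)$, $\cM(0,-1)$ and $\cM$ have no higher cohomology, and their spaces of sections have dimensions $a$, $b$ and $n$. Theorem \ref{thm:bei} gives a resolution
\[
0\to\cV=\cO(-1,0)^a\oplus\cO(0,-1)^b\xrightarrow{\ V\ }\cO^n\to\cM\to0 ,
\]
and we may scale $V$ so that $\det V=F$. Define $W_0$ by $A_{W_0}=VV^*$. It is block positive, and $\det A_{W_0}=FF^*$. Write $p_i=(x_i,\bar x_i)$ with $|x_i|=1$. The kernel of $W_0[x_i]$ is spanned by a unit vector $y_i$.

We claim that the functionals $\ell_i(B)=y_i^*B[x_i]y_i$ on $M_2\otimes M_n$ are linearly independent. Tensor the resolution of $\cM$ with its conjugate and with $\cO(1,1)$. Since the two curves are transversal, the result is an exact sequence
\[
0\to(\cV\otimes\overline{\cV})(1,1)\to\big(\cV^n\oplus\overline{\cV}^{\,n}\big)(1,1)\to M_n\otimes\cO(1,1)\to\bigoplus_i\C_{p_i}\to0 .
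\]
The first two terms have no higher cohomology. So the last map is surjective on global sections, where it is given by the $\ell_i$. This proves the claim. The $\ell_i$ are real on Hermitian matrices, so they remain independent there.

Consider the smallest eigenvalue of $W_0[x]$, for $|x|=1$, as a function on $S$. Near $p_i$ it is simple and equals $|F|^2$ times a positive smooth function. By transversality it has a nondegenerate minimum at $p_i$. For small Hermitian $B$, the smallest eigenvalue of $(W_0+B)[x]$ therefore has a unique local minimum near $p_i$. The value $\mu_i(B)$ of this minimum is a smooth function of $B$, with $\mu_i(0)=0$ and differential $\ell_i$ at $0$. By the implicit function theorem, there are arbitrarily small $B$ with
\[
\mu_1(B)>0,\qquad \mu_2(B)=\dots=\mu_m(B)=0 .
\]
For these $B$, the matrix $W=W_0+B$ is block positive, and $d_B=\det A_W$ has exactly $m-1$ zeros on $S$.

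It remains to see that $d_B$ is irreducible when $B$ is small. In a real affine chart around $p_1$, the holomorphic function $FF^*$ has a nondegenerate critical point at $p_1$. So $d_B$ has a unique critical point nearby. By symmetry this point is real, and $d_B$ does not vanish there because $\mu_1(B)>0$. Hence the curve $d_B=0$ is smooth near $p_1$. Suppose that $d_B$ had a nontrivial factorization for a sequence $B\to0$. After scaling and passing to a subsequence, the two factors would converge to $F$ and $F^*$. They would then have a common zero near $p_1$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:lower}]
The upper bound is part of Theorem \ref{thm:main}. Padding $W$ with zeros and using Theorem \ref{thm:char}, we see that $\kappa$ is nondecreasing. For the lower bound we may thus assume that $n=2a$ is even.

Take $2a$ great circles on $S$, no three through a point. Let $F_1$ be the product of the real equations of the first $a$ of them, and let $F_2$ be the product for the others. These forms have bidegree $(a,a)$ and meet transversally in $2a^2$ points, all real. By Bertini's theorem, $F=F_1+\tau F_2$ is smooth for general nonreal $\tau$. Its zeros on $S$ are these $2a^2$ points. Let $W$ be given by Lemma \ref{lem:example}. If $W$ has a normal form of order $k$, then Theorem \ref{thm:char} and Proposition \ref{prop:zeros} give
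\[
2k\ge(2a^2-1)-(a^2+a)=a(a-1)-1 .
\]
Since $a(a-1)$ is even, $k\ge\binom a2$.

For $n=4$ we use the form of bidegree $(3,1)$ given in affine coordinates by
\[
F=w\left(z^3-\tfrac13\right)-z^2 ,
\]
which is the equation of the three-point gravitational lens in \cite{MPW}. It defines the graph of a rational function of degree three, so the curve is smooth. The equation $F(z,\bar z)=0$ has the solution $z=0$. It also has the nine solutions $z=\omega\theta$, where $\omega^3=1$ and $\theta$ is one of the three real roots of $\theta^3-\theta=\frac13$. These are all the zeros on $S$, since $F$ and $F^*$ have intersection number $10$. Lemma \ref{lem:example} gives a matrix $W$ with $N=9$. Proposition \ref{prop:zeros} yields $2k\ge9-6$, so $\kappa(4)\ge2=k_4$.
\end{proof}

\section{Separability of qubit--qudit states}\label{sec:sep}

To deduce Theorem \ref{thm:sep}, we show that singular admissible matrices can be replaced by invertible ones.

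\begin{lemma}\label{lem:perturb}
If $R$ is admissible, then there is a Hermitian matrix $H$ such that $H$ is positive definite on $\ker R$ and $H^\Gamma$ is negative definite on $\ker R^\Gamma$.
\end{lemma}

\begin{proof}
Let $\alpha=(u,v)$ and $J$ be constructed from $R$ as in the proof of Theorem \ref{thm:char}, so that $\ker u=\ker R$ and $\ker v=\ker R^\Gamma$. Let $\mathbf M$ be the complex \eqref{eq:monad} with $\beta=\alpha^*J$, and let $\cU$ be its cohomology. By Lemma \ref{lem:vanish}, a morphism $\cU\to\cU(-2,-2)$ vanishes on every circle, so it is zero. By Serre duality, $H^2(\mathcal{E}nd\,\cU)=0$.

The complex $\mathcal{H}om(\mathbf M,\mathbf M)$ is quasi-isomorphic to $\mathcal{E}nd\,\cU$. Its terms are sums of line bundles $\cO(a,b)$ with $a,b\ge-1$, so its global sections compute the cohomology of $\mathcal{E}nd\,\cU$. The vanishing of $H^2$ therefore says that every morphism $\cO^c\to\cO(1,1)^c$ has the form $\beta\alpha'+\beta'\alpha$, with $\alpha'\colon\cO^c\to E$ and $\beta'\colon E\to\cO(1,1)^c$. Apply this to $A_I$ and take Hermitian parts. We get
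\[
A_I=\alpha^*J\delta+\delta^*J\alpha
\]
for some $\delta=(u',v')\colon\cO^c\to E$. By \eqref{eq:pair}, this means that $I=Z_1+Z_2^\Gamma$, where
\[
Z_1=u^*J_1u'+u'^*J_1u,\qquad Z_2=v^*J_2v'+v'^*J_2v .
\]
As Hermitian forms, $Z_1$ vanishes on $\ker R$ and $Z_2$ vanishes on $\ker R^\Gamma$. The matrix $H=I-2Z_1$ satisfies $H^\Gamma=-I+2Z_2$, so it has both properties.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sep}]
Let $\mathcal R_k$ be the set of matrices $R$ with the signatures in the statement. For $R\in\mathcal R_k$ and any $4k\times2n$ matrix $Y$, put
\[
W(R,Y)=Y^*R^{-1}Y-\big((Y^\Gamma)^*(R^\Gamma)^{-1}Y^\Gamma\big)^\Gamma .
\]
This matrix is block positive by Theorem \ref{thm:main}. We claim that, for $k=k_n$, every block positive matrix is a limit of matrices $P+Q^\Gamma+W(R,Y)$ with $P,Q\succeq0$ and $R\in\mathcal R_k$.

Start from a normal form \eqref{eq:nf} of order at most $k$. By adding direct summands $R_0$ to $R$ and zero rows to $Y$, we can make the order equal to $k$. With $H$ as in Lemma \ref{lem:perturb}, put $R_\varepsilon=R+\varepsilon H$. For small $\varepsilon>0$, the zero eigenvalues of $R$ become positive and those of $R^\Gamma$ become negative. So $R_\varepsilon\in\mathcal R_k$. Since $H$ is definite on $\ker R$, block inversion shows that the compression of $R_\varepsilon^{-1}$ to $\im R$ converges to $R^+$. The same holds for $R_\varepsilon^\Gamma$. Hence $P+Q^\Gamma+W(R_\varepsilon,Y)$ converges to \eqref{eq:nf}, which proves the claim.

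A state is separable if and only if it has nonnegative trace against every block positive matrix \cite{HHH}. Moreover, $\rho$ is separable if and only if $\rho^T$ is. By the claim, $\rho$ is therefore separable exactly when $\rho^\Gamma\succeq0$ and $\tr(\rho^TW(R,Y))\ge0$ for all $R\in\mathcal R_k$ and all $Y$.

Let $\eta\in\C^2\otimes\C^{2k}\otimes\C^2\otimes\C^n$ be the vector of entries of $Y$. The vector of entries of $Y^\Gamma$ is $\Pi\eta$, and so
\[
\tr\big(\rho^TW(R,Y)\big)=\eta^*\big(R^{-1}\otimes\rho\big)\eta-\eta^*\Pi\big((R^\Gamma)^{-1}\otimes\rho^\Gamma\big)\Pi\eta .
\]
This is nonnegative for all $\eta$ if and only if \eqref{eq:sep} holds.
\end{proof}

\begin{thebibliography}{99}
\small
\bibitem{ADHM} M.~F. Atiyah, V.~G. Drinfeld, N.~J. Hitchin, and Yu.~I. Manin. Construction of instantons. \emph{Phys. Lett. A} 65, 1978.
\bibitem{BH} W. Barth and K. Hulek. Monads and moduli of vector bundles. \emph{Manuscripta Math.} 25, 1978.
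\bibitem{Bei} A.~A. Beilinson. Coherent sheaves on $\P^n$ and problems of linear algebra. \emph{Funct. Anal. Appl.} 12, 1978.
\bibitem{BRSS} G. Blekherman, B. Rai\c{t}\u{a}, I. Shankar, and R. Sinn. Weak and strong extremal biquadratics. arXiv preprint, 2022.
\bibitem{BCR} J. Bochnak, M. Coste, and M.-F. Roy. \emph{Real Algebraic Geometry}. Springer, 1998.
\bibitem{Buc} N.~P. Buchdahl. Stable 2-bundles on Hirzebruch surfaces. \emph{Math. Z.} 194, 1987.
\bibitem{BS} A. Buckley and K. \v{S}ivic. New examples of extremal positive linear maps. \emph{Linear Algebra Appl.} 598, 2020.
\bibitem{Choi} M.-D. Choi. Completely positive linear maps on complex matrices. \emph{Linear Algebra Appl.} 10, 1975.
\bibitem{DPS} A.~C. Doherty, P.~A. Parrilo, and F.~M. Spedalieri. Complete family of separability criteria. \emph{Phys. Rev. A} 69, 2004.
\bibitem{DKMV} M.~A. Dritschel, I. Klep, S. McCullough, and J. Vol\v{c}i\v{c}. Addendum to ``Factoring non-negative operator valued trigonometric polynomials in two variables''. arXiv:2608.23073, 2026.
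\bibitem{Faw} H. Fawzi. The set of separable states has no finite semidefinite representation except in dimension $3\times2$. \emph{Comm. Math. Phys.} 386, 2021.
\bibitem{HK} K.-C. Ha and S.-H. Kye. Construction of exposed indecomposable positive linear maps between matrix algebras. \emph{Linear Multilinear Algebra} 64, 2016.
\bibitem{HS} C. Hanselka and R. Sinn. Positive semidefinite univariate matrix polynomials. \emph{Math. Z.} 292, 2019.
\bibitem{HHMS} L.~O. Hansen, A. Hauge, J. Myrheim, and P.~{\O}. Sollid. Extremal entanglement witnesses. \emph{Int. J. Quantum Inf.} 13, 2015.
\bibitem{Hil} D. Hilbert. \"Uber tern\"are definite Formen. \emph{Acta Math.} 17, 1893.
\bibitem{HHH} M. Horodecki, P. Horodecki, and R. Horodecki. Separability of mixed states: necessary and sufficient conditions. \emph{Phys. Lett. A} 223, 1996.
\bibitem{Hor} P. Horodecki. Separability criterion and inseparable mixed states with positive partial transposition. \emph{Phys. Lett. A} 232, 1997.
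\bibitem{KCKL} B. Kraus, J.~I. Cirac, S. Karnas, and M. Lewenstein. Separability in $2\times N$ composite quantum systems. \emph{Phys. Rev. A} 61, 2000.
\bibitem{Lan} S.~G. Langton. Valuative criteria for families of vector bundles on algebraic varieties. \emph{Ann. of Math.} 101, 1975.
\bibitem{MM} W.~A. Majewski and M. Marciniak. On the structure of positive maps between matrix algebras. arXiv:0705.0798, 2007.
\bibitem{MPW} S. Mao, A.~O. Petters, and H.~J. Witt. Properties of point mass lenses on a regular polygon and the problem of maximum number of images. In \emph{Proceedings of the Eighth Marcel Grossmann Meeting}, 1999.
\bibitem{Per} A. Peres. Separability criterion for density matrices. \emph{Phys. Rev. Lett.} 77, 1996.
\bibitem{Qua} R. Quarez. On the real zeros of positive semidefinite biquadratic forms. \emph{Comm. Algebra} 43, 2015.
\bibitem{Sti} W.~F. Stinespring. Positive functions on $C^*$-algebras. \emph{Proc. Amer. Math. Soc.} 6, 1955.
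\bibitem{Sto} E. St{\o}rmer. Positive linear maps of operator algebras. \emph{Acta Math.} 110, 1963.
\bibitem{Tang} W.-S. Tang. On positive linear maps between matrix algebras. \emph{Linear Algebra Appl.} 79, 1986.
\bibitem{Wit} E. Witt. Zerlegung reeller algebraischer Funktionen in Quadrate. Schiefk\"orper \"uber reellem Funktionenk\"orper. \emph{J. Reine Angew. Math.} 171, 1934.
\bibitem{Wor1} S.~L. Woronowicz. Positive maps of low dimensional matrix algebras. \emph{Rep. Math. Phys.} 10, 1976.
\bibitem{Wor2} S.~L. Woronowicz. Nonextendible positive maps. \emph{Comm. Math. Phys.} 51, 1976.
\end{thebibliography}

\end{document}
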